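\documentclass[leqno,10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\K{\mathbb K}\def\Qb{\overline{\mathbb Q}}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cB{\mathcal B}\def\cL{\mathcal L}
\def\sgq{\sigma_q}\def\Sgq{\Sigma_q}
\def\a{\alpha}\def\de{\delta}\def\la{\lambda}\def\om{\omega}\def\ep{\varepsilon}
\def\uk{{}^*k}\def\uK{{}^*\K}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

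\title{Siegel--Shidlovskii and H\"older theorems for $q$-series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of the theorems of Siegel--Shidlovskii and Beukers for linear
$q$-difference systems, $q$ being a variable. It concerns the solutions $f(x,q)$ with integral
Taylor coefficients, cyclotomic denominators and subexponential growth, a class that contains the
$q$-hypergeometric multiple sums with torsion parameters. Let $\a(q)$ be an algebraic function
that vanishes at $0$ and is multiplicatively independent of $q$. Away from the singularities of
the system, every algebraic relation among the series $f(\a(q),q)$ is the specialization of a
relation among the functions. We deduce that the parameterized Galois group of the system limits
the differential relations of these series with respect to $q$, and that each of them is either
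algebraic or hypertranscendental. Neither the growth condition nor the condition on $\a$ can be
dropped.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper joins Siegel's method to the parameterized Galois theory of $q$-difference equations.
Our purpose is to find the algebraic and differential relations among the $q$-series obtained by
giving a value to $x$ in the solutions of a linear system $Y(qx)=A(x)Y(x)$. The outcome is a
$q$-analogue of the Siegel--Shidlovskii theorem, in the strong form due to Beukers, and a general
hypertranscendence theorem with respect to the variable $q$.

Hardouin and Singer \cite{HS} measure the differential relations among the solutions of such a
system by a linear differential algebraic group. Di Vizio and Hardouin \cite{DVHa} define a
version of this group over the field of rational functions, and compute it from the curvatures,
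that is, from the reductions of the system in which $q$ becomes a root of unity. For the variable
$x$ the theory has led to a complete answer: by \cite{ADH}, a Laurent series solution is rational
or hypertranscendental. But many series of partition theory and of enumerative combinatorics depend
on $q$ alone. They are values $f(\a(q),q)$ of a solution, and they satisfy no functional equation
that Galois theory could use. The derivation $\frac d{dq}$ is considered in \cite{DVHb} and
\cite{DH}, where $x$ remains a free variable. The difficulty is that specialization can create
relations. For instance $\prod_{n\geq0}(1-xq^n)$ is hypertranscendental in $x$, while its value at
$x=q$ is essentially Dedekind's eta function and satisfies an algebraic differential equation.

For linear differential equations, specialization is controlled by the Siegel--Shidlovskii theorem
\cite{Shi} and by its refinement \cite{Beu}: at a nonzero regular algebraic point, the values of
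$E$-functions satisfy only the relations that come from the functions. The search for a
$q$-analogue has produced theorems of irrationality and of linear independence, among them those of
Andr\'e \cite{And}, Di Vizio \cite{DV}, and Amou, Matala-aho and V\"a\"an\"anen \cite{AMV}. We know
of no earlier result that treats relations of arbitrary degree for a general class of systems.

We work over the algebraic closure $k$ of $\Q(q)$. The role of the $E$-functions is played by the
\emph{tempered series} of \S\ref{sec:tempered}, which are defined, like them, by a functional
equation and by arithmetic conditions on the coefficients. The $q$-exponential, the $q$-logarithm,
the Rogers--Ramanujan series and, more generally, the $q$-hypergeometric multiple sums of the
appendix are tempered. Call $\a\in k$ torsion if it is a root of unity times a rational power of
$q$. We prove that \emph{at a regular point $\a$ that is not torsion, every algebraic relation over
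$k$ among the values of a tempered solution is the specialization of a relation over $k(x)$}
(Theorem \ref{thm:lift}). Both the growth condition and the exclusion of torsion points are
necessary (see \S\ref{sec:example}).

The proof uses the product formula on $\Q(q)$ that comes from the Mahler measure. For it, $q$ has
height zero, so that all the points $q^m\a$ have the same height, and the coefficients of a
tempered series have negligible height. We show that a relation among formal series in $q$ holds
at almost every place where $\a$ is small. An interpolation determinant then gives the result.

As an application we pass from the derivation $x\frac d{dx}$ to the derivation $q\frac d{dq}$. We
prove that \emph{the values and their derivatives in $q$ are at least as independent as the
functions and their derivatives in $x$} (Theorem \ref{thm:diff}). In this way the groups of
\cite{HS} and \cite{DVHa} give information on series in $q$ alone. Finally we prove that \emph{the
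value of a tempered series at a point that is not torsion is either algebraic or
hypertranscendental} (Theorem \ref{thm:holder}). For example, if $c$ is a nonzero algebraic number
and not a root of unity, then neither
\[
\prod_{n\geq1}(1-cq^n)\qquad\text{nor}\qquad\sum_{n\geq0}\frac{c^nq^{n^2}}{(1-q)\cdots(1-q^n)}
\]
satisfies an algebraic differential equation over $\C(q)$. For $c=1$ both are modular, up to a
power of $q$, and both satisfy such an equation.

\section{Tempered series}\label{sec:tempered}

Let $\K=\bigcup_{e\geq1}\Qb((q^{1/e}))$ be the field of Puiseux series, with its valuation $\ord$,
and let $k$ be the algebraic closure of $\Q(q)$ in $\K$. The derivation $\de=q\frac d{dq}$ acts on
$\K$, on $k$, and coefficientwise on $k((x))$. The last field also carries the $k$-linear operators
$\sgq:f(x)\mapsto f(qx)$ and $\partial=x\frac d{dx}$. We have
\begin{equation}\label{eq:comm}
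\sgq\partial=\partial\sgq,\qquad \sgq\de=(\de-\partial)\sgq.
\end{equation}
An element $y\in\K$ is \emph{hypertranscendental} if $y,\de y,\de^2y,\dots$ are algebraically
independent over $k$. Since $y$ has algebraic coefficients, this is the same as independence over
$\C(q)$. We consider systems
\begin{equation}\label{eq:sys}
\sgq Y=AY,\qquad A\in\GL_\nu(k(x)).
\end{equation}

\begin{defn}
A \emph{point} is a nonzero element $\a\in k$ with $\ord\a>0$. We write $\a_m=q^m\a$. The point
$\a$ is \emph{torsion} if $\a^e=q^a$ for some integers $e,a\geq1$. It is \emph{regular} for
\eqref{eq:sys} if $A$ is defined and invertible at $\a_m$ for all $m\geq0$.
\end{defn}

Only finitely many points fail to be regular for a given system. If
$f=\sum a_n(q)x^n\in\Qb[[q,x]]$, its \emph{value} at a point $\a$ is
$f(\a)=\sum a_n\a^n\in\K$. Evaluation extends to a ring homomorphism on the $k[x]$-algebra
generated by $\Qb[[q,x]]$. We write $\oint$ for the mean over the circle $|q|=1$.

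\begin{defn}\label{defn:tempered}
A series $f=\sum_{n\geq0}a_n(q)x^n$ is \emph{tempered} if there is a number field $K$ such that:
\begin{itemize}
\item[(T1)] $f\in\cO_K[[q,x]]$, and each $a_n$ is a rational function whose finite poles are roots
of unity;
\item[(T2)] $f$ satisfies a nonzero linear $q$-difference equation with coefficients in $\Qb(q,x)$;
\item[(T3)] there is $\eta\in(0,1)$ such that, for every embedding of $K$ in $\C$,
\[
\oint\log^+\max_{j\leq n}|a_j(q)|=O(n^\eta).
\]
\end{itemize}
\end{defn}

Proposition \ref{prop:sums} provides a large supply of such series.

\begin{lemma}\label{lemma:ring}
The tempered series form a ring, which is stable under $\sgq$, $\partial$ and $\de$.
\end{lemma}

\begin{proof}
Condition (T1) is clearly preserved. Condition (T2) says that $f$ lies in a finite dimensional
$\sgq$-stable space over $\Qb(q,x)$. It is preserved by sums and products and, in view of
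\eqref{eq:comm}, by $\partial$ and $\de$. The only case of (T3) that is not immediate is that of
$\de f$.

By (T2), the $a_n$ satisfy a linear recurrence whose coefficients are polynomials in $q$ and $q^n$.
Hence $a_n$ has degree $O(n^2)$. Let $S(q)=\sum|q-\beta|^{-1/2}$, where $\beta$ runs, with
multiplicities, over the $O(n^3)$ zeros and poles of the nonzero functions among $a_0,\dots,a_n$.
On the unit circle we have $|\de a_j|\leq|a_j|S^2$ for $j\leq n$. The mean of $|q-\beta|^{-1/2}$ is
bounded independently of $\beta$, so concavity gives
$\oint\log^+S\leq\log(1+\oint S)=O(\log n)$.
\end{proof}

\begin{lemma}\label{lemma:growth}
Let $f$ be tempered, fix an embedding of $K$ in $\C$, and let $\eta<\eta'<1$.
\begin{enumerate}
\item The series $f$ is holomorphic for $|q|<1$, $|x|<1$.
\item For almost every $z$ on the unit circle there is a constant $c(z)$ such that
$\log|a_n(\rho z)|\leq c(z)(1+n^{\eta'})$ for all $n\geq0$ and all $\rho\in[0,1]$.
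\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_n$ be the Poisson integral of $\log^+\max_{j\leq n}|a_j|$. The rational functions $a_j$ have
no pole in the open disc, so the Poisson--Jensen formula gives $\log|a_j|\leq u_n$ there, for
$j\leq n$. We have $u_n=O(n^\eta)$ uniformly on compact subsets of the disc, which proves the first
assertion. By the Hardy--Littlewood maximal inequality, the set of $z$ such that
$\sup_{\rho<1}u_n(\rho z)>n^{\eta'}$ has measure $O(n^{\eta-\eta'})$. These measures have a finite
sum when $n$ runs over the powers of $2$, and the second assertion follows from the
Borel--Cantelli lemma.
\end{proof}

In \S\ref{sec:example} and \S\ref{sec:diff} we shall need the following theorem of Adamczewski,
Dreyfus and Hardouin. It is proved over $\C$, and applies here after embedding $k$ in $\C$.

\begin{thm}[{\cite[Theorem 1.2, Case Q]{ADH}}]\label{thm:ADH}
Let $f\in k((x))$ satisfy a nonzero linear $q$-difference equation with coefficients in $k(x)$. If
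$f\notin k(x)$, then $f,\partial f,\partial^2f,\dots$ are algebraically independent over $k(x)$.
\end{thm}

\section{Lifting of the algebraic relations at a non-torsion point}\label{sec:lift}

This section is devoted to the following theorem.

\begin{thm}\label{thm:lift}
Let $Y=(y_1,\dots,y_\nu)^t$ be a solution of \eqref{eq:sys} with tempered entries, and let $\a$ be
a regular non-torsion point. For every $R\in k[X_1,\dots,X_\nu]$ such that $R(Y(\a))=0$, there is
$\widetilde R\in k[x,X_1,\dots,X_\nu]$, of the same degree in $X$, such that
\[
\widetilde R(x,Y)=0\qquad\text{and}\qquad\widetilde R(\a,X)=R(X).
\]
Moreover
$\trdeg_kk\big(y_1(\a),\dots,y_\nu(\a)\big)=\trdeg_{k(x)}k(x)(y_1,\dots,y_\nu)$.
\end{thm}

\begin{rmk}
By \eqref{eq:comm}, the series $\de^a\partial^by_i$ with $a+b\leq J$ satisfy a block triangular
system for which $\a$ is still regular, and they are tempered. So the theorem also shows that every
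algebraic differential equation among the $y_i(\a)$ is the restriction to the curve $x=\a(q)$ of an
algebraic partial differential equation among the $y_i(x,q)$.
\end{rmk}

Everything rests on the linear case.

\begin{prop}\label{prop:linear}
Let $Y=(1,y_1,\dots,y_r)^t$ have tempered entries, linearly independent over $k(x)$, and suppose
that $\sgq Y=AY$ with $A\in\GL_{r+1}(\Qb(q,x))$. If $\a$ is a regular non-torsion point, then
$1,y_1(\a),\dots,y_r(\a)$ are linearly independent over $k$.
\end{prop}

\begin{cor}\label{cor:large}
Let $g_1,\dots,g_p$ be tempered series that are linearly independent over $k(x)$, and let $\a$ be a
non-torsion point. Then $g_1(\a_m),\dots,g_p(\a_m)$ are linearly independent over $k$ for all large
$m$.
\end{cor}

\begin{proof}
The space spanned over $\Qb(q,x)$ by $1$ and the $\sgq^jg_i$ has finite dimension and is
$\sgq$-stable. Choose a basis $Y=(1,y_1,\dots,y_r)^t$ among these generators. It remains
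independent over $k(x)$, because $k$ is algebraic over $\Qb(q)$, and it satisfies a system with an
invertible matrix. We have $(g_i)=TY$ for a rational matrix $T$ of rank $p$. For large $m$, the
point $\a_m$ is regular and $T(\a_m)$ has rank $p$, so Proposition \ref{prop:linear} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Let $\rho_d$ be the dimension of the $k(x)$-space spanned by the monomials of degree at most $d$ in
the $y_i$. Since $Y(\a_{m+1})=A(\a_m)Y(\a_m)$ and $\a$ is regular, the $k$-space spanned by the
values of these monomials at $\a_m$ does not depend on $m\geq0$. By Corollary \ref{cor:large} its
dimension is at least $\rho_d$. So the relations among the values form a subspace of
$k[X]_{\leq d}$ of codimension at least $\rho_d$.

The relations among the functions form a $k[x]$-submodule of $k[x][X]_{\leq d}$, whose quotient is
torsion free of rank $\rho_d$. This submodule is therefore a direct summand, and its specialization
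at $x=\a$ has codimension $\rho_d$. The specialization consists of relations among the values, so
it is the space of all of them. In particular the two algebras have the same Hilbert function,
hence the same transcendence degree.
\end{proof}

We now prove Proposition \ref{prop:linear}. Suppose that $\la_0Y(\a)=0$ for a nonzero row
$\la_0\in k^{r+1}$. Then $r\geq1$. Write $Y=\sum Y_nx^n$. Write $A^{-1}=B/b$, where $b$ and the
entries of $B$ are polynomials in $q$ and $x$, and $b(\a_m)\neq0$ for all $m\geq0$. Define nonzero
rows by $\la_{m+1}=\la_mB(\a_m)$. From $bY=B\,\sgq Y$ we get
\begin{equation}\label{eq:transport}
\la_{m+1}Y(\a_{m+1})=b(\a_m)\,\la_mY(\a_m),
\end{equation}
so that $\la_mY(\a_m)=0$ for all $m\geq0$.

Choose a number field $K$ containing the coefficients of $Y$, $B$ and $b$, and a finite extension
$L\subset k$ of $K(q)$ containing $\a$ and the entries of $\la_0$. After enlarging $K$ and $L$, we
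may suppose that $L$ is the function field of a smooth projective geometrically irreducible curve
$C$ over $K$, and that the zeros of $q$ on $C$ are $K$-rational. The inclusion $L\subset\K$ singles
out one of these zeros, which we call $o_0$. Replacing $(\a,\la_0)$ by $(\a_m,\la_m)$ for a large
$m$, we may also suppose that $\a$ vanishes at every zero of $q$.

\subsection{A product formula for which $q$ has height zero}

Let $\mathrm m$ denote the logarithmic Mahler measure. We consider three kinds of absolute values
on $\Q(q)$, with the following measure.
\begin{itemize}
\item The \emph{Gauss places}: for each prime $p$, the $p$-adic Gauss norm, with mass $1$.
\item The \emph{geometric places}: for each nonconstant irreducible $\pi\in\Z[q]$, taken up to
sign, which is neither $q$ nor cyclotomic, the absolute value $e^{-\ord_\pi}$, with mass
$\mathrm m(\pi)$.
\item The \emph{archimedean places}: for each transcendental $z$ with $|z|=1$, the absolute value
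$\phi\mapsto|\phi(z)|$. These carry the Haar probability measure of the circle.
\end{itemize}
For $\phi\in\Q(q)^*$ the integral of $\log|\phi|$ is zero, as one checks on the primes and on the
irreducible polynomials. This is the product formula behind Moriwaki's height \cite{Mor}.

Let $\Omega$ be the set of extensions of these absolute values to $L$. We share each mass among the
extensions in proportion to the local degrees. Above an archimedean place $z$, the extensions are
the embeddings $L\to\C$ with $q\mapsto z$, and they have equal weights. Taking norms, we get
\begin{equation}\label{eq:product}
\int_\Omega\log|\phi|_\om\,d\om=0\qquad\text{for all }\phi\in L^*.
\end{equation}
The archimedean part of $\Omega$ has mass $1$, and $|q|_\om=1$ for all $\om$.

We use the maximum norm on vectors, and put $H_n(\om)=\max_{j\leq n}|Y_j|_\om\geq1$. By (T1), each
entry of $Y_j$ is a polynomial with coefficients in $\cO_K$ divided by a product of cyclotomic
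polynomials. So $H_n=1$ at the Gauss places and at the geometric places. By (T3),
\begin{equation}\label{eq:size}
\int_\Omega\log H_n=O(n^\eta),
\end{equation}
for some $\eta<1$. We fix $\eta'\in(\eta,1)$. Since $|q|_\om=1$, the norms $|B(\a_m)|_\om$ are
bounded independently of $m$ by a function with integrable logarithm. Hence there is a function
$\kappa\geq1$ on $\Omega$ such that
\begin{equation}\label{eq:kappa}
|\la_m|_\om\leq\kappa(\om)^{m+1}\quad\text{for all }m\geq0,\qquad\int_\Omega\log\kappa<\infty.
\end{equation}

\begin{lemma}\label{lemma:height}
The number $h=\int_\Omega\log^+|\a|_\om=\int_\Omega\log^+|1/\a|_\om$ is positive.
\end{lemma}

\begin{proof}
The two integrals agree by \eqref{eq:product}. Let $\Pi\in\Z[q,X]$ be irreducible with
$\Pi(q,\a)=0$. Let $d$ be its degree in $X$, let $\Pi_d$ be its leading coefficient, and let
$\a^{(1)},\dots,\a^{(d)}$ be its roots. At a nonarchimedean place of $\Q(q)$, the sum
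$\log|\Pi_d|+\sum_i\log^+|\a^{(i)}|$ vanishes by Gauss's lemma. At an archimedean place $z$, it is
the mean of $\log|\Pi(z,X)|$ over $|X|=1$. Integration gives $dh=\mathrm m(\Pi)$. By Boyd's theorem
\cite{Boy}, an integer polynomial of logarithmic Mahler measure zero is, up to sign, a product of a
Laurent monomial and of cyclotomic polynomials evaluated at Laurent monomials. So $h=0$ would make
$\a$ torsion.
\end{proof}

\subsection{Continuation of the relation}

So far the relation is known only in the completion of $L$ at $o_0$, and $o_0$ is not a place of
$\Omega$. The next lemma makes it a global relation.

\begin{lemma}\label{lemma:global}
For almost every $\om\in\Omega$ such that $|\a|_\om<1$, and for every $m\geq0$, the series
$\sum_n\la_mY_n\a_m^n$ converges to $0$ for the absolute value $\om$.
\end{lemma}

\begin{proof}
For a place $w$ of $K$, let $\C_w$ be the completion of an algebraic closure of $K_w$, and let
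$C_w$ be the analytic curve attached to $C$ over $\C_w$. It is a Riemann surface if $w$ is
archimedean and a Berkovich curve otherwise. We use three facts, which are classical over $\C$ and
can be found in \cite[Chapter 3]{Berk} in the other case. The map $q$ from $C_w$ to the projective
line is finite, flat and open. A connected smooth curve remains connected when finitely many
$\C_w$-points are removed. An analytic function on such a curve that vanishes on a nonempty open
set is zero.

Put $U_w=\{|q|<1\}\subset C_w$. Each connected component of $U_w$ maps onto the open unit disc, and
so contains a zero of $q$. The vector $Y$ is analytic on the open unit bidisc over $\C_w$, by (T1)
if $w$ is finite and by Lemma \ref{lemma:growth} otherwise.

\emph{Step 1: continuation along a component.}
Let $Z$ be the finite set of poles of $\a$, and let $\xi\in U_w\smallsetminus Z$. On a small
connected neighborhood of $\xi$, the function $\a$ is bounded and $|q|\leq\rho<1$. So
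$\Phi_m=\la_mY(\a_m)$ is a meromorphic function on this neighborhood for all large $m$, and
$\Phi_{m+1}=b(\a_m)\Phi_m$ as in \eqref{eq:transport}. We say that the relation holds at $\xi$ if
these functions vanish. By the identity principle this condition is open and closed. It therefore
defines a set $U_w^+\smallsetminus Z$, where $U_w^+$ is a union of components of $U_w$.

A zero $o$ of $q$ belongs to $U_w^+$ if and only if $\la_0Y(\a)=0$ in the completion $L_o$. The set
$S$ of these zeros is thus independent of $w$, and it contains $o_0$.

\emph{Step 2: the relation holds on every component.}
For $\phi\in L$ put
\[
T(\phi)=\sum_{o\in S}\Tr_{L_o/K((q))}(\phi)\in K((q)).
\]
Suppose that $\phi$ is integral over $\cO_K[q]$. Then $\phi$ is analytic and bounded on $U_w$, and
the bound is $1$ if $w$ is finite. For every $w$, the series $T(\phi)$ is the Taylor expansion at
$0$ of the trace of $\phi$ from $U_w^+$ to the open unit disc. This trace is bounded, again by $1$
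if $w$ is finite. So the coefficients of $T(\phi)$ lie in $\cO_K$, and by Parseval's formula they
tend to zero at every archimedean place. Hence $T(\phi)$ is a polynomial.

The integral elements span $L$ over $K(q)$. So $T$ is a $K(q)$-linear form from $L$ to $K(q)$, and
$T(\phi)=\Tr_{L/K(q)}(e\phi)$ for some $e\in L$. The trace form on
$L\otimes_{K(q)}K((q))=\prod_oL_o$ is nondegenerate. Therefore the image of $e$ in $L_o$ is $1$ for
$o\in S$ and $0$ for $o\notin S$. As $o_0\in S$, we get $e=1$. Thus $S$ contains all the zeros of
$q$, and $U_w^+=U_w$ for every $w$.

\emph{Step 3: passage to the places of $\Omega$.}
Let $|\a|_\om<1$. In each of the three cases below, $\om$ gives a point $\xi$ of some $C_w$ at
which $|\a|<1$. On the part of $U_w$ near $\xi$, the functions $\Phi_m$ are then defined for all
$m\geq0$, and they vanish by Step 2. Write $\Phi_{m,M}=\sum_{n<M}\la_mY_n\a_m^n\in L$.

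If $\om$ is geometric, it corresponds to a zero $\xi$ of $\a$ such that $q(\xi)$ is a nonzero
algebraic number and not a root of unity. By Kronecker's theorem $|q(\xi)|<1$ at some place, so
$\xi$ lies in some $U_w$. Since $\Phi_m=0$ near $\xi$, the order of $\Phi_{m,M}$ at $\xi$ tends to
infinity with $M$.

If $\om$ is a Gauss place, it is induced by a point $\xi\in C_w$ above the Gauss point, for a
finite $w$. The Gauss point is in the closure of the open unit disc and $q$ is an open map, so
$\xi$ is in the closure of $U_w$. At the points of $U_w$ near $\xi$ we have $|Y_n|\leq1$ and
$\Phi_m=0$, whence $|\Phi_{m,M}|\leq|\la_m||\a|^M$. By continuity this inequality holds at $\xi$.

If $\om$ is archimedean, it is a point $\xi\in C_w$ such that $z=q(\xi)$ is transcendental of
modulus $1$. The map $q$ is unramified at $\xi$, so the end of the radius $[0,z]$ lifts to a path
ending at $\xi$, along which $|\a|\leq\rho<1$. For almost every $z$, Lemma \ref{lemma:growth} shows
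that the series converges uniformly on this path, its endpoint included. The sum is continuous and
vanishes before the endpoint, so it vanishes at $\xi$.
\end{proof}

\subsection{A zero estimate}

\begin{lemma}\label{lemma:zero}
There is a constant $c$ with the following property. Let $n,M,N\geq0$ be integers with $M>n+c$ and
$rM+N>(r+1)n+c$. Let $P=(P_0,\dots,P_r)^t$ be a vector of polynomials in $k[x]$ of degree at most
$n$, such that
\[
\mathrm{(I)}\quad P\equiv P_0Y\pmod{x^M},\qquad\qquad
\mathrm{(II)}\quad\la_mP(\a_m)=0\ \text{ for }0\leq m<N.
\]
Then $P=0$.
\end{lemma}

\begin{proof}
The constants implied in this proof depend only on $A$ and $Y$. The operator $\Sgq=A^{-1}\sgq$
makes $k(x)^{r+1}$ a $q$-difference module, and $\Sgq Y=Y$. Let $V$ be the submodule generated by
$P$.

Suppose first that $V$ is proper. The rows that annihilate $V$ form a nonzero submodule of the dual
module. This submodule contains a simple one, which is isomorphic to one of the finitely many
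composition factors $S_1,\dots,S_p$ of the dual module. Fix a nonzero element $e_i$ in each $S_i$.
The morphisms from $S_i$ to the dual module form a finite dimensional $k$-space. So the images of
the $e_i$ under all these morphisms span a finite dimensional $k$-space $\cL$ of rows, which does
not depend on $P$. After multiplication by a common denominator, we may suppose that these rows are
polynomial. By construction there is a nonzero $\ell\in\cL$ with $\ell P=0$.

The map $\ell\mapsto\ell Y$ is injective on $\cL$, because the entries of $Y$ are independent over
$k(x)$. As $\cL$ has finite dimension, $\ell Y$ vanishes to order $O(1)$ at $x=0$. By (I) we have
$P_0\cdot\ell Y\equiv0\pmod{x^M}$, so $P_0$ vanishes to order at least $M-O(1)$. If $c$ is large,
this forces $P_0=0$, and then $P=0$ by (I).

Suppose now that $V=k(x)^{r+1}$. Then $\Delta=\det(P,\Sgq P,\dots,\Sgq^rP)$ is nonzero. Its product
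with a fixed polynomial is a polynomial of degree at most $(r+1)n+O(1)$. For $j\leq r$, condition
(I) shows that $\Sgq^jP-\sgq^j(P_0)Y$ vanishes to order at least $M-O(1)$ at $x=0$. By
multilinearity, $\Delta$ vanishes there to order at least $rM-O(1)$. Next,
\[
\Sgq^jP=A(x)^{-1}\cdots A(q^{j-1}x)^{-1}P(q^jx),
\]
so $\la_m(\Sgq^jP)(\a_m)$ is a multiple of $\la_{m+j}P(\a_{m+j})$. By (II), the nonzero row $\la_m$
annihilates all the columns of $\Delta$ at $\a_m$ when $0\leq m<N-r$. Counting the zeros of
$\Delta$, we find $rM+N\leq(r+1)n+O(1)$. This is impossible if $c$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}

Fix $\ep\in(0,1/r)$. Fix also a measurable set $E$ of places at which $|\a|_\om<1$ and the
conclusion of Lemma \ref{lemma:global} holds. We require that there be constants $\rho<1$ and $c_0$
such that, on the archimedean part of $E$,
\begin{equation}\label{eq:E}
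|\a|_\om\leq\rho,\qquad\log H_j(\om)\leq c_0(1+j^{\eta'})\quad\text{for all }j\geq0.
\end{equation}
By Lemmas \ref{lemma:growth} and \ref{lemma:global} and by monotone convergence, $E$ can be chosen
so that $h_E=\int_E\log|1/\a|_\om$ is as close to $h$ as we wish. The constants implied below may
depend on $\ep$ and $E$, but not on $n$ or $\om$.

For large $n$ put
\[
M=\lfloor(1+1/r-\ep)n\rfloor,\qquad N=\lceil2r\ep n\rceil.
\]
These integers satisfy the inequalities of Lemma \ref{lemma:zero}. Conditions (I) and (II) are
given by $rM$ and $N$ linear forms in the $(r+1)(n+1)$ coefficients of $P$. These forms are defined
over $L$, and by the lemma they have no common nontrivial zero. Among the forms (I), choose a basis
of their span. Complete it with $N'$ of the forms (II) to a basis of all the linear forms. Then
\[
r\ep n\leq(r+1)(n+1)-rM\leq N'\leq N.
\]
Let $\Theta\in L^*$ be the determinant of the chosen forms. We estimate it at each place $\om$.

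A form (I) has coefficients of absolute value at most $H_M(\om)$. By \eqref{eq:kappa}, a form (II)
has coefficients of absolute value at most $\kappa(\om)^N\max(1,|\a|_\om)^n$.

For $\om\in E$ we can do better. Let $[x^j]$ denote the coefficient of $x^j$. Lemma
\ref{lemma:global} gives the following identity of linear forms over the completion of $L$ at $\om$:
\[
\la_mP(\a_m)=\sum_{j<M}\la_m\,[x^j](P-P_0Y)\,\a_m^j-\sum_{j\geq M}\la_m\,[x^j](P_0Y)\,\a_m^j.
\]
Here we have used $M>n$. The first sum lies in the span of the forms (I), so we may remove it
without changing $\Theta$. If $\om$ is nonarchimedean, the coefficients of the second sum have
absolute value at most $\kappa(\om)^N|\a|_\om^M$. If $\om$ is archimedean, they are bounded by
\[
(r+1)\kappa(\om)^N\sum_{j\geq M}H_j(\om)|\a|_\om^j
\leq\kappa(\om)^N|\a|_\om^M\exp\big(O(n^{\eta'})\big),
\]
by \eqref{eq:E} and the inequality $(M+i)^{\eta'}\leq M^{\eta'}+i^{\eta'}$.

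At an archimedean place, the expansion of the determinant brings a further factor
$\exp(O(n\log n))$. Altogether, we have
\[
\log|\Theta|_\om\leq rM\log H_M(\om)
+N'\Big(N\log\kappa(\om)+n\log^+|\a|_\om-M\,\mathbf 1_E(\om)\log|1/\a|_\om\Big)
+\mathbf 1_{\mathrm{arch}}(\om)\,O(n^{1+\eta'}).
\]
We integrate this inequality over $\Omega$, using \eqref{eq:product} and \eqref{eq:size}. We then
divide by $N'n\geq r\ep n^2$ and let $n$ tend to infinity. The result is
\[
0\leq2r\ep\int_\Omega\log\kappa+h-(1+1/r-\ep)h_E.
\]
Letting $\ep\to0$ and $h_E\to h$, we obtain $0\leq-h/r$. This contradicts Lemma
\ref{lemma:height}, and the proposition is proved.\qed

\section{The example of the $q$-logarithm}\label{sec:example}

The series
\[
\ell(x)=\sum_{n\geq1}\frac{x^n}{1-q^n},\qquad\ell-\sgq\ell=\frac x{1-x},
\]
is tempered by Proposition \ref{prop:sums}. For a nonzero algebraic number $c$, the values of its
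derivatives at the point $cq$ are the generating series of weighted divisor sums:
\[
E_j(c)=(\partial^j\ell)(cq)=\sum_{n\geq1}\Big(\sum_{d\mid n}d^jc^d\Big)q^n.
\]

\begin{prop}
If $c$ is not a root of unity, the series $E_j(c)$, $j\geq0$, are algebraically independent over $k$.
\end{prop}

\begin{proof}
If $g$ is rational, then $g-\sgq g$ has either no pole or at least two poles in $q^\Z$. So $\ell$
is not rational, and the $\partial^j\ell$ are algebraically independent over $k(x)$ by Theorem
\ref{thm:ADH}. The vector $(1,\ell,\dots,\partial^J\ell)^t$ satisfies a unipotent system whose only
finite pole is $x=1$. Every point is regular for this system, and Theorem \ref{thm:lift} applies.
\end{proof}

The same example shows that the hypotheses of Theorem \ref{thm:lift} are needed. At the torsion
point $q$ we meet the Eisenstein series of weights $4$ and $8$, and the relation
\[
\big(1+240E_3(1)\big)^2=1+480E_7(1)
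\]
does not come from the functions. Now consider $\ell(2x)$. It satisfies (T1) and (T2), and it
satisfies the estimate (T3) with $\eta=1$. Its derivatives take the values $E_j(1)$ at the regular
non-torsion point $q/2$. So the condition $\eta<1$ cannot be replaced by $\eta\leq1$.

\section{The parameterized Galois group and the derivatives with respect to $q$}\label{sec:diff}

Parameterized Galois theory describes the relations among the series $\partial^jy_i$. We are
interested here in the series $\de^j(y_i(\a))$. The two derivations are linked by the chain rule
\begin{equation}\label{eq:chain}
\de\big(f(\a_m)\big)=\Big(\de f+\Big(m+\frac{\de\a}\a\Big)\partial f\Big)(\a_m).
\end{equation}
The system identifies the values at all the points $\a_m$, and for large $m$ the right-hand side is
dominated by $\partial f$. This observation leads to the two theorems below.

\begin{thm}\label{thm:diff}
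Let $Y=(y_1,\dots,y_\nu)^t$ be a solution of \eqref{eq:sys} with tempered entries, and let $\a$ be
a regular non-torsion point. For every $J\geq0$,
\[
\trdeg_kk\big(\de^j(y_i(\a)):i\leq\nu,\ j\leq J\big)\ \geq\
\trdeg_{k(x)}k(x)\big(\partial^jy_i:i\leq\nu,\ j\leq J\big).
\]
In particular, if the $y_i$ are differentially independent over $k(x)$ for $\partial$, then the
$y_i(\a)$ are differentially independent over $k$ for $\de$.
\end{thm}

\begin{thm}\label{thm:holder}
Let $f$ be a tempered series and let $\a$ be any non-torsion point. Then $f(\a)$ either belongs to
$k$ or is hypertranscendental.
\end{thm}

We give three consequences before the proofs.

\begin{cor}\label{cor:holder}
Let $f\notin k(x)$ be tempered. Let $(1,f,\dots,\sgq^{r-1}f)$ be a basis of the $k(x)$-space
spanned by $1$ and the $\sgq^jf$. Then $f(\a)$ is hypertranscendental at every non-torsion point
that is regular for the system satisfied by this basis, hence at all but finitely many non-torsion
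points.
\end{cor}

\begin{proof}
At such a point $f(\a)\notin k$ by Proposition \ref{prop:linear}, and Theorem \ref{thm:holder}
applies.
\end{proof}

Let $G_J$ be the generic Galois group of the $J$-th iterated prolongation of the $q$-difference
module attached to \eqref{eq:sys}, in the sense of \cite[\S1]{DVHa}. The groups $G_J$ describe the
parameterized generic Galois group order by order, and \cite[\S2]{DVHa} computes them from the
curvatures.

\begin{cor}
Suppose that \eqref{eq:sys} has a fundamental matrix $Y$ with tempered entries. At every regular
non-torsion point $\a$, and for all $J\geq0$,
\[
\trdeg_kk\big(Y(\a)\big)=\dim G_0,\qquad
\trdeg_kk\big(Y(\a),\de(Y(\a)),\dots,\de^J(Y(\a))\big)\geq\dim G_J.
\]
\end{cor}

\begin{proof}
The $\sgq$-constants of $k((x))$ form the algebraically closed field $k$. So the entries of
$Y,\dots,\partial^JY$ generate a Picard--Vessiot extension for the $J$-th prolongation. Its
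transcendence degree is the dimension of its Galois group \cite[Theorem 1.13]{vdPS}. That group and
$G_J$ are the automorphism groups of two fiber functors on the same category, so they have the same
dimension. We conclude by applying Theorems \ref{thm:lift} and \ref{thm:diff} to the vector of all
the entries of $Y$.
\end{proof}

\begin{cor}
Let $f\neq0$ be a tempered solution of a linear $q$-difference equation of order $\nu\geq2$. Embed
$k$ in $\C$ with $|q|\neq1$, and suppose that the derived group of the neutral component of the
difference Galois group is $\mathrm{SL}_\nu$ or $\mathrm{Sp}_\nu$. Then
$f(\a),f(q\a),\dots,f(q^{\nu-1}\a)$ are differentially independent over $k$ at every non-torsion
point that is regular for the companion system.
\end{cor}

\begin{proof}
Under this hypothesis, $f,\dots,\sgq^{\nu-1}f$ are differentially independent for $\partial$ by
\cite[Corollary 3.1]{DHR}, and Theorem \ref{thm:diff} applies.
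\end{proof}

\subsection{The generic point of a $q$-orbit}

Fix a non-torsion point $\a$. Let $\cR\subset k((x))$ be the $k(x)$-space spanned by the tempered
series. By Lemma \ref{lemma:ring} it is a ring, stable under $\partial$ and $\de$, and each of its
elements satisfies a linear $q$-difference equation over $k(x)$. Let $s$ be a new variable, which
will stand for $m$, and put
\[
F=k(x,s),\qquad\cR_F=\cR\otimes_{k(x)}F\subset k((x))(s),\qquad
D=\de+\Big(s+\frac{\de\a}\a\Big)\partial,\qquad Ds=0.
\]

\begin{lemma}\label{lemma:leading}
\begin{enumerate}
\item If the leading coefficients of $v_1,\dots,v_p\in\cR[s]$ are algebraically independent over
$k(x)$, then $v_1,\dots,v_p$ are algebraically independent over $F$.
\item If $u\in\cR_F$ and $u\notin F$, then $u,Du,D^2u,\dots$ are algebraically independent over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first assertion, divide each $v_i$ by the power of $s$ equal to its degree. A relation over
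$F$ can be normalized so that its coefficients are polynomials in $1/s$, not all divisible by
$1/s$. Setting $1/s=0$ gives a nonzero relation among the leading coefficients.

For the second assertion, we may multiply $u$ by an element of $F^*$ and subtract an element of
$F$. So we may suppose that $u\in\cR[s]$ and that its leading coefficient $v$ is not in $k(x)$. By
Theorem \ref{thm:ADH}, the $\partial^jv$ are algebraically independent over $k(x)$. They are the
leading coefficients of the $D^ju$, and the first assertion applies.
\end{proof}

Let $c=\sum_ic_i(s)x^i$ be a nonzero element of $k[x,s]$. Then $c(\a_m,m)\neq0$ for all large $m$.
Indeed, for each nonzero $c_i$ the valuation of $c_i(m)$ is eventually constant, so the term of
lowest degree in $x$ eventually has the smallest valuation. Every $u\in\cR_F$ therefore has a value
$u[m]\in\K$ at $(x,s)=(\a_m,m)$ for all large $m$, and this value lies in $k$ if $u\in F$. By
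\eqref{eq:chain} we have $(Du)[m]=\de(u[m])$.

Fix a nonprincipal ultrafilter on $\N$, and let $\uk\subset\uK$ be the ultrapowers of the
differential fields $k\subset\K$. We view $\K$ inside $\uK$ through the constant sequences, so that
$\K\cap\uk=k$. The map $u\mapsto(u[m])_m$ is a ring homomorphism from $\cR_F$ to $\uK$. It sends
$F$ into $\uk$ and carries $D$ to $\de$.

\begin{lemma}\label{lemma:ultra}
The induced map $\cR_F\otimes_F\uk\to\uK$ is injective.
\end{lemma}

\begin{proof}
The space $\cR_F$ has a basis over $F$ made of tempered series. A nontrivial linear relation over
$\uk$ among finitely many of them would give nontrivial relations over $k$ among their values at
$\a_m$, for infinitely many $m$. This contradicts Corollary \ref{cor:large}.
\end{proof}

From now on we view $\cR_F\otimes_F\uk$ as a differential subring of $\uK$.

\subsection{Proofs of Theorems \ref{thm:diff} and \ref{thm:holder}}

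\begin{proof}[Proof of Theorem \ref{thm:diff}]
Choose a transcendence basis $\partial^{j_1}y_{i_1},\dots,\partial^{j_p}y_{i_p}$ of the field on
the right-hand side. These series are the leading coefficients of the elements
$v_l=D^{j_l}y_{i_l}$ of $\cR[s]$. By Lemmas \ref{lemma:leading} and \ref{lemma:ultra}, the $v_l$
are algebraically independent over $\uk$.

On the other hand, $Y(\a_m)=T_mY(\a)$ with $T_m\in\GL_\nu(k)$. So
$v_l[m]=\de^{j_l}(y_{i_l}(\a_m))$ is a $k$-linear combination of the series $\de^j(y_i(\a))$ with
$j\leq J$. Hence each $v_l$ is a $\uk$-linear combination of these series. They have therefore
transcendence degree at least $p$ over $\uk$, and a fortiori over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
We may suppose that $f\neq0$. Put $y=f(\a)$.

\emph{Step 1: $y$ belongs to $\cR_F\otimes_F\uk$.}
Let $Y=(f,\dots,\sgq^{\nu-1}f)^t$ be a basis of the $k(x)$-space spanned by the $\sgq^jf$. Choose
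$m_1$ such that $\a_{m_1}$ is regular for the system satisfied by $Y$. The entries of
$\sgq^{m_1}Y$ form a basis of the same space, so $cf=\ell\,\sgq^{m_1}Y$ for a nonzero $c\in k[x]$
and a polynomial row $\ell$. Let $e$ be the order of $c$ at $x=\a$. Applying $\partial^e$ and
evaluating at $\a$, we find that $y$ is a $k$-linear combination of the entries of the vectors
$(\partial^jY)(\a_{m_1})$, $j\leq e$. These vectors together satisfy a prolonged system, for which
$\a_{m_1}$ is regular. So the same holds with $\a_m$ in place of $\a_{m_1}$, for every $m\geq m_1$.
Thus $y$ is a $\uk$-linear combination of the entries of the $\partial^jY$.

It follows that all the $\de^jy$ lie in $\cR_F\otimes_F\uk$. Write each of them as a finite sum
$\sum_l\mu_lv_l$, with $v_l\in\cR_F$ and with $\mu_l\in\uk$ linearly independent over $F$. Let $W$
be the $F$-space spanned by all the $v_l$ that occur. It is the smallest $F$-subspace of $\cR_F$
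such that $W\otimes_F\uk$ contains all the $\de^jy$.

\emph{Step 2: $W$ is stable under $D$.}
If $\de^jy=\sum\mu_lv_l$, then
\[
\sum\mu_l\,Dv_l=\de^{j+1}y-\sum(\de\mu_l)v_l\in W\otimes_F\uk.
\]
The $\mu_l$ being independent over $F$, each $Dv_l$ belongs to $W$.

\emph{Step 3: conclusion.}
Suppose that $y$ is not hypertranscendental. Then there is $J$ such that all the $\de^jy$ lie in
$k(y,\dots,\de^Jy)$. Choose a finitely generated $F$-subalgebra $\cB$ of $\cR_F$ such that
$\cB\otimes_F\uk$ contains $y,\dots,\de^Jy$, and put $V=\cR_F\cap\Frac(\cB)$.

The $\cB$-module $\cR_F/V$ embeds in a vector space over $\Frac(\cB)$. Hence
$(\cR_F/V)\otimes_F\uk$ embeds in a free module over $\Frac(\cB)\otimes_F\uk$. The last ring is a
localization of $\cB\otimes_F\uk$, which is a domain by Lemma \ref{lemma:ultra}. So
$(\cR_F/V)\otimes_F\uk$ is torsion free over $\cB\otimes_F\uk$. Each $\de^jy$ is a quotient of two
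elements of $\cB\otimes_F\uk$, so its image in this module is zero. This means that $W\subset V$.

Thus $W$ is a $D$-stable subspace of a field of finite transcendence degree over $F$. By Lemma
\ref{lemma:leading} we have $W\subset F$. Therefore $y\in\K\cap\uk=k$.
\end{proof}

\subsection{Some hypertranscendental $q$-series}

We write $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$. The three series $f$ below are tempered by
Proposition \ref{prop:sums}, and every point is regular for the systems that we consider.

\begin{exa}
The series $f=(x;q)_\infty=\sum(-1)^nq^{n(n-1)/2}x^n/(q;q)_n$ satisfies $f=(1-x)\sgq f$, an
equation with no nonzero rational solution. By Corollary \ref{cor:holder}, $(\a;q)_\infty$ is
hypertranscendental at every non-torsion point. Taking $\a=-zq(1-q)$, we see that Jackson's
$q$-exponential $\prod_{n\geq0}(1+z(1-q)q^n)$ is hypertranscendental in $q$ for \emph{every}
nonzero algebraic number $z$. Taking $\a=pq$, we reach the same conclusion for
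$\prod_{n\geq1}(1-q^n)/(1-pq^n)$, the generating series of the number of conjugacy classes of
$\GL_n(\mathbb F_p)$ \cite{FF}, because its numerator is differentially algebraic.
\end{exa}

\begin{exa}
The Rogers--Ramanujan series $f=\sum a_nx^n$, with $a_n=q^{n(n-1)}/(q;q)_n$, satisfies
$f=\sgq f+x\sgq^2f$. A linear relation over $k(x)$ among $1$, $f$ and $\sgq f$ would give
$\sum_i(u_i+v_iq^{n-i})a_{n-i}=0$ for large $n$, with finitely many $u_i,v_i\in k$, not all zero.
The nonzero terms of this sum have valuations $n^2-(2i+1)n+O(1)$ and $n^2-2in+O(1)$. These are
distinct for large $n$, so there is no such relation. Hence $f(\a)$ is hypertranscendental at every
non-torsion point. For $\a=cq$ this is the second series of the introduction.
\end{exa}

\begin{exa}
Irrational algebraic points arise from the kernel method. By \cite[\S4]{JPR}, the length generating
series of the partially directed paths in the wedge $|Y|\leq X$ has the form
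\[
u(t)+v(t)\sum_{n\geq0}(-1)^nt^{n^2}Q(t)^n,\qquad Q(t)=\frac{1-3t^2-\sqrt{(1-t^2)(1-5t^2)}}{2t},
\]
with $u$ and $v\neq0$ algebraic. Put $q=t^2$. The sum is the value of $f=\sum q^{n(n-1)/2}x^n$ at
$\a=-tQ(t)$, and $\a$ is not torsion since it is ramified at $q=1$. We have $f=1+x\sgq f$, and the
valuation argument above shows that $f$ is not rational. So the generating series is
hypertranscendental.
\end{exa}

\subsection{Comparison with known results in \cite{DV}, \cite{AMV} and \cite{Bom}}

Di Vizio \cite{DV} also takes $q$ to be a variable, and obtains an irrationality theorem for the
values of global $q$-Gevrey series under a condition on their Newton polygon. She uses the usual
product formula of a function field. In \cite{And} and \cite{AMV}, $q$ is an algebraic number. In
both settings $q$ has positive height and $(q;q)_n$ has height of order $n^2$. For the product
formula \eqref{eq:product} the first height is zero and the second is $o(n)$.

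Proposition \ref{prop:linear} is modelled on Bombieri's theorem on global relations among values of
$G$-functions \cite{Bom}. There the height of an exceptional point is bounded in terms of the size
of the functions and of the degree of the relation. Tempered series form a ring of functions of
size zero, which is why the degree plays no role here. Moreover the relation need not be assumed
global, thanks to Lemma \ref{lemma:global}. Step 2 of its proof is a variant of Fatou's classical
argument on power series with integer coefficients. The simultaneous approximations and the
determinant $\Delta$ follow the Chudnovskys \cite{CC}. Zero estimates of the type of Lemma
\ref{lemma:zero} were proved for $q$-difference systems in \cite{AMV} and by Bertrand \cite{Bert}.
The use of an interpolation determinant in place of Siegel's lemma is due to Laurent \cite{Lau}.

Our theorems concern series in the variable $q$, and they give no transcendence result for an
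algebraic numerical value of $q$. They do not cover simultaneous values at two points that are
multiplicatively independent modulo $q$. Nor do they decide which torsion points are exceptional, a
question that is closely tied to the modularity of $q$-hypergeometric series.

\appendix

\section{The $q$-hypergeometric sums are tempered}

\begin{prop}\label{prop:sums}
Let $Q$ be a polynomial of degree at most $2$ in $\mathbf n=(n_1,\dots,n_d)$ that maps $\N^d$ to
$\N$. Let $l_0,\dots,l_p$ be affine forms with coefficients in $\N$, each $n_i$ having a positive
coefficient in $l_0$. Let $\xi_i$ and $\zeta_j$ be roots of unity, let $a_j,b_j\geq1$ be integers,
and let $\epsilon_j=\pm1$. Then the series
\[
\sum_{\mathbf n\in\N^d}\xi_1^{n_1}\cdots\xi_d^{n_d}\,q^{Q(\mathbf n)}
\prod_{j=1}^p(\zeta_jq^{a_j};q^{b_j})_{l_j(\mathbf n)}^{\epsilon_j}\ x^{l_0(\mathbf n)}
\]
is tempered, with $\eta=3/4$.
\end{prop}

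\begin{proof}
Condition (T1) is clear. The coefficient of $x^n$ is a finite multiple sum of proper
$q$-hypergeometric terms. By the theorem of Wilf and Zeilberger \cite{WZ} (see also \cite{GL}), it
satisfies a nonzero linear recurrence whose coefficients are polynomials in $q$ and $q^n$. This
gives (T2).

That coefficient has $O(n^d)$ terms. On the unit circle, the modulus of each term is that of a
product of $p$ symbols of length $O(n)$ or of their inverses. So for (T3) it is enough to prove
that
\begin{equation}\label{eq:poch}
\oint\max_{m\leq n}|S_m|=O(n^{2/3}\log n),\qquad
S_m=\log|(\zeta q^a;q^b)_m|=\sum_{j<m}\psi_{a+bj},
\end{equation}
where $\zeta$ is a root of unity and $\psi_u=\log|1-\zeta q^u|$.

The Fourier expansion $\psi_u=-\mathrm{Re}\sum_{l\geq1}\zeta^lq^{lu}/l$ gives
$|\oint\psi_u\psi_v|\leq\gcd(u,v)^2/(uv)$. Put $n'=a+bn$. For $u\leq n'$ we have
\[
\sum_{v\leq n'}\frac{\gcd(u,v)^2}{uv}\leq\sum_{g\mid u}\frac gu\sum_{v'\leq n'}\frac1{v'}
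=O(\log^2n).
\]
Hence $\oint S_m^2=O(n\log^2n)$ uniformly for $m\leq n$. Let $T=\lceil n^{2/3}\rceil$. There are
$O(n^{1/3})$ multiples $m$ of $T$ up to $n$, so the maximum of $|S_m|$ over these multiples has
$L^2$ norm $O(n^{2/3}\log n)$. Any other $S_m$ differs from one of them by at most
$T\max_{u\leq n'}|\psi_u|$. Finally $\oint e^{|\psi_u|/2}$ is finite and independent of $u$, so
concavity gives
\[
\oint\max_{u\leq n'}|\psi_u|\leq2\log\sum_{u\leq n'}\oint e^{|\psi_u|/2}=O(\log n).
\]
This proves \eqref{eq:poch}.
\end{proof}

\end{document}
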